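\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem*{claim}{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\one}{\mathbf 1}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\title{The Oberwolfach problem for expanders, with optimal cycle lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an $n$-vertex graph or digraph which is $d$-regular, where $d$ is at least polylogarithmic in $n$, and whose second singular value $\lambda$ is at most $(1-\gamma)d$. We prove that $G$ decomposes into any given $2$-factors with the right total number of edges, provided that all their cycles have length at least a constant times $1+\log(n/d)/\log(d/\lambda)$. Up to the constant, this bound is needed even to find a single cycle. In particular, random regular graphs of degree $n^{\eps}$ decompose into any given $2$-factors of girth at least $C/\eps$.
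\end{abstract}
\maketitle

\section{Introduction}

Two of the oldest results on graph decompositions concern $2$-factors. Walecki split $K_n$ into Hamilton cycles for every odd $n$, and Kirkman split $K_{15}$ into triangle factors. In 1967 Ringel asked whether any $2$-factor can take the place of these two. This question, the Oberwolfach problem, was answered for large $n$ by Glock, Joos, Kim, K\"uhn and Osthus~\cite{GJKKO}. They also asked to what extent the host graph needs to be complete.

\begin{problem}\label{prob}
Which regular graphs decompose into arbitrarily prescribed $2$-factors, and how short may the cycles of these factors be?
\end{problem}

Here $G$ \emph{decomposes} into $F_1,\dots,F_r$ if $E(G)$ can be partitioned into copies of $F_1,\dots,F_r$. Much is known for dense hosts. Keevash and Staden~\cite{KS} treated dense typical graphs. Their proof, like that of~\cite{GJKKO}, relies on the work of Keevash on designs~\cite{Kee}. Very recently, Kang, Methuku and Oviedo~\cite{KMO} determined the asymptotic degree thresholds, and so proved a conjecture from~\cite{GJKKO}. For Hamilton cycles, K\"uhn and Osthus~\cite{KO} showed that linear degree and robust expansion suffice. This settled Kelly's conjecture for large tournaments.

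For sparse hosts the natural assumption is spectral. Given a regular graph or digraph $G$, let $\lambda(G)$ be the second largest singular value of its adjacency matrix. If $d/\lambda(G)$ is a large constant, then a $d$-regular graph is Hamiltonian~\cite{DMMPS}, and Dragani\'c, Kim, Lee, Munh\'a Correia, Pavez-Sign\'e and Sudakov~\cite{DKL} showed that it has an approximate Hamilton decomposition. For Hamiltonicity under weaker expansion see Brada\v{c} and Janzer~\cite{BJ}. Factors with short cycles are harder to find, even one at a time. Han, Kohayakawa, Morris and Person~\cite{HKMP} found any given $2$-factor under an eigenvalue condition which forces $d\ge n^{2/3}$. Hyde, Morrison, M\"uyesser and Pavez-Sign\'e~\cite{HMMP} found a factor of cycles of length $\Theta(\log^3n)$ when $\lambda(G)\le d/(C\log^3 n)$.

We solve Problem~\ref{prob} for expanders of at least polylogarithmic degree, up to a constant factor in the cycle lengths. If $G$ is a $d$-regular graph on $n$ vertices with $d$ even, a \emph{factor list} for $G$ consists of $d/2$ graphs, each $2$-regular and on $n$ vertices. If $G$ is a $d$-regular digraph, a factor list consists of $d$ digraphs on $n$ vertices, each a disjoint union of directed cycles. The \emph{girth} of a list is the length of its shortest cycle.

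\begin{theorem}\label{thm:gap}
For every $\gamma>0$ there is a $C$ such that the following holds. Let $G$ be a $d$-regular digraph, or a $d$-regular graph with $d$ even, on $n\ge3$ vertices. Suppose that $d\ge(\log n)^C$ and $\lambda:=\lambda(G)\le(1-\gamma)d$. Then $G$ decomposes into every factor list of girth at least
\[
C\left(1+\frac{\log(n/d)}{\log(d/\lambda)}\right).
\]
\end{theorem}

The girth bound is best possible up to the value of $C$. To see this, take a non-bipartite Ramanujan graph from~\cite{LPS}, of degree $q+1\ge18$ and order $m$. Its girth is at least $\frac23\log_qm$. Replace each vertex by an independent set of any fixed size. The resulting graph has $d/\lambda\ge\sqrt q/2$, and it has no odd cycle shorter than $\frac16\log(n/d)/\log(d/\lambda)$.

A notable feature of Theorem~\ref{thm:gap} is that cycles of bounded length are allowed in hosts of polynomially small density. We record this case, together with a dense case which contains the theorem of K\"uhn and Osthus on Kelly's conjecture.

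\begin{cor}\label{cor}
There is an absolute constant $C$ such that the following hold.
\begin{enumerate}[label=\rm(\roman*)]
\item If $d\ge(\log n)^C$ is even, then with high probability the random $d$-regular graph on $n$ vertices decomposes into every factor list of girth at least $C\log n/\log d$.
\item Every sufficiently large regular tournament decomposes into every factor list of girth at least $C$.
\end{enumerate}
\end{cor}

We derive Theorem~\ref{thm:gap} from the next result, which does not need a constant spectral gap. Its only parameter $\tau$ is the usual spectral bound on the mixing time of the random walk on $G$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds. Let $G$ be a $d$-regular digraph, or a $d$-regular graph with $d$ even, on $n$ vertices. Let $\tau\ge2$ be an integer with
\[
\left(\frac{\lambda(G)}{d}\right)^{\tau}\le\frac{d}{\tau n}\qquad\text{and}\qquad d\ge\tau^C.
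\]
Then $G$ decomposes into every factor list of girth at least $C\tau$.
\end{theorem}

The proof uses neither the regularity lemma nor the existence of designs. It does not cover very short cycles in dense hosts, so it complements~\cite{GJKKO,KMO,KS} rather than containing them. It also does not reach constant degree, where we expect the same conclusion.

\begin{conj}\label{conj}
Theorem~\ref{thm:gap} remains true if $d\ge(\log n)^C$ is replaced by $d\ge C$.
\end{conj}

Section~\ref{sec:sketch} outlines the argument and Section~\ref{sec:prelim} contains the probabilistic and embedding tools. The theorems are proved in Section~\ref{sec:main}, and Section~\ref{sec:end} discusses open questions.

\section{Proof sketch}\label{sec:sketch}

A random Eulerian orientation reduces the problem to digraphs. We regard the $d$ factors as colours. We set aside a sparse random set of arcs and, for each colour, a small random set of vertices. A random greedy process packs cycles of the right lengths into almost all of the rest. Using the reserved arcs and vertices, we then complete every factor and cover every unreserved arc. The difficulty is to deal with the reserved arcs which remain. The host may have large girth, so it need not contain any of the dense gadgets normally used for this purpose.

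Our absorber is built from paths alone. Its basic part is a \emph{wire}, an alternating path $x\to\cdot\leftarrow\cdot\to\dots\to y$ shared by two colours. One colour covers the forward arcs and the other covers the backward arcs. After some further paths have been attached, the first colour behaves as if it had used an arc $xy$, and the second as if it had not. Thus a wire simulates an arc between any two vertices. Exchanging the two roles changes $\Theta(\tau)$ arcs in each colour. We pair these changes so that they cancel along paths of length $O(\tau)$. This is why the absorber fits into cycles of length $O(\tau)$.

With simulated arcs available, the problem becomes algebraic. Any two possible leftovers have the same degrees, so they differ by a matrix with zero row and column sums. We construct a sparse family of alternating $6$-cycles such that each of these matrices is the sum of a subfamily. To do so, we route the reserved arcs through a product of simplices and fill in the resulting $1$-cycle by $2$-faces. Robustly matchable graphs turn this identity into an actual recolouring. Each step loses only a power of $\tau$, and never a power of $n/d$.

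The idea of one efficient absorber for all leftovers within a reserve comes from the refined absorption of Delcourt and Postle~\cite{DP}. The use of robustly matchable graphs is due to Montgomery~\cite{Mon}, and the random routing is that of Valiant~\cite{Val}. The approximate step is a version of R\"odl's method~\cite{Rodl}, preceded by a correction of weights in the spirit of~\cite{GKLO}. Since the cycles may have unbounded length, we analyse it by tracking operator norms.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Digraphs have no loops or parallel arcs, but may have opposite arcs. We write $\|\cdot\|$ for the Euclidean and operator norms, and $a=b\pm c$ for $|a-b|\le c$. All constants in $O(\cdot)$ are absolute.

Until the end of Section~\ref{sec:proof}, $G=(V,E)$ is a digraph as in Theorem~\ref{thm:main}. Let $P$ be its adjacency matrix divided by $d$, let $J$ be the matrix with all entries $1/n$, and let $\rho:=\|P-J\|=\lambda(G)/d$. The inequality $\rho^\tau\le d/(\tau n)$ persists when $\tau$ is replaced by a multiple. So, after increasing $C$, we may assume that $\tau$ exceeds any given constant. The rows and columns of $P$ have norm $d^{-1/2}$. Hence
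\begin{equation}\label{eq:mix}
\text{any product of at least $\tau+2$ factors $P$ or $P^T$ has all entries $(1\pm1/\tau)/n$.}
\end{equation}
In particular $n\le d^{\tau+2}\le d^{2\tau}$. We fix
\[
h:=128\tau,\quad s:=3h+1,\quad p:=\tau^{-25},\quad \alpha:=\tau^{-105},\quad \delta:=\tau^{-160},\quad k:=1/\delta,\quad \eps:=d^{-1/10}.
\]
As $C$ is large, $\log n$ and all the fixed powers of $\tau$ which occur below are at most $d^{1/1000}$.

A \emph{token} is a pair $(v,i)\in V\times[d]$. We say that it lies \emph{at} $v$ and has \emph{colour} $i$. Let $N(v)$ be the set of in- and outneighbours of $v$. A multiset of tokens is \emph{$\beta$-sparse} if, for all $v$ and $i$, it has at most $\beta d$ tokens at $v$ and at most $\beta d$ tokens in $N(v)\times\{i\}$. By double counting, it then has at most $\beta n$ tokens of each colour. A set of arcs is \emph{$\beta$-sparse} if each vertex is incident with at most $\beta d$ of them.

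\subsection{Probabilistic tools}

We use Chernoff's bound and the matrix version of Freedman's inequality.

\begin{lemma}[Tropp~\cite{Tro}]\label{lem:freedman}
Let $(S_t)$ be a martingale of real $m\times m$ matrices with $S_0=0$, whose differences $B_t$ satisfy $\|B_t\|\le R$. Suppose that $\sum_t\EE_{t-1}B_tB_t^T$ and $\sum_t\EE_{t-1}B_t^TB_t$ always have norm at most $\sigma^2$. Then
\[
\PP[\|S_t\|\ge x\text{ for some }t]\le2m\exp\left(-\frac{x^2/2}{\sigma^2+Rx/3}\right).
\]
\end{lemma}

The next lemma is a form of the local lemma, compare~\cite{HSS,WW}.

\begin{lemma}\label{lem:select}
Let $(\xi_a)_{a\in I}$ be finitely many independent random variables, with a symmetric notion of conflict between their values. Suppose that $\sum_{a'\ne a}\PP[\xi_a,\xi_{a'}\text{ conflict}]\le1/4$ for each $a$. Then with positive probability there is no conflict. Moreover, if functions $f_a$ take values in $[0,b]$ and $\sum_a\EE f_a(\xi_a)\le\mu$, then
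\[
\PP\Big[\sum_af_a(\xi_a)\ge5\mu\ \Big|\ \text{no conflict}\Big]\le e^{-\mu/b}.
\]
\end{lemma}

\begin{proof}
Let $z(S)$ be the probability that there is no conflict within $S\subseteq I$. Then $z(S)\ge z(S-a)/2$ for $a\in S$. Indeed, by induction on $|S|$,
\[
z(S-a)-z(S)\le\sum_{a'\in S-a}\PP[\xi_a,\xi_{a'}\text{ conflict}]\,z(S-a-a')\le z(S-a)/2.
\]
So $z(I)>0$, and conditioning multiplies the expectation of a nonnegative function of $(\xi_a)_{a\in S}$ by at most $z(I\sm S)/z(I)\le2^{|S|}$. Now expand $\prod_a(1+2f_a/b)$, which is at least $\exp(\sum_af_a/b)$. Its conditional expectation is at most $e^{4\mu/b}$, and Markov's inequality completes the proof.
\end{proof}

In all applications we have $\mu/b\ge d^{1/2}$ and consider at most $n^3$ sums. So there is an outcome without conflicts in which each sum is less than the corresponding $5\mu$.

\subsection{Embedding results}

We begin with robustly matchable graphs.

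\begin{lemma}\label{lem:template}
Let $T\ge1$ and $0\le m\le T$. There is a bipartite graph $H(T,m)$ with classes $U,U'$, with $O(T)$ vertices and maximum degree at most $100$, which has $T$ \emph{special} vertices in $U$ such that deleting any $m$ of them leaves a graph with a perfect matching.
\end{lemma}

\begin{proof}
By \cite[Lemma~2.8]{Mon}, for all $r\ge r_0$ there is a bipartite graph of maximum degree at most $100$ with classes $U'$ and $U_1\cup U_2$, where $|U'|=3r$ and $|U_1|=|U_2|=2r$, such that $U'$ can be matched onto the union of $U_1$ and any $r$ vertices of $U_2$. Take $r=T+r_0$. Keep only $r+m$ vertices of $U_2$, and call $T$ of them special.
\end{proof}

Let $\delta/2\le q\le1$, $X\subseteq E$ and $Z\subseteq V$. Let $M$ be the adjacency matrix of $X$ divided by $qd$, and let $D$ be the diagonal matrix with diagonal $\one_Z/q$. We call $(X,Z)$ \emph{$q$-good} if
\begin{enumerate}[label=(G\arabic*)]
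\item $\|M-P\|\le\eps$ and $\|PDP-P^2\|\le\eps$;
\item all row sums of $MD$ and all column sums of $DM$ are $1\pm\eps$.
\end{enumerate}
Let $e_v$ denote the unit vectors. The matrices $M$ and $PDP$ are weighted sums of the matrices $e_xe_y^T/d$ for $xy\in E$, and of the matrices $Pe_ve_v^TP$ for $v\in V$, respectively. Each of these two families $(B_r)$ satisfies
\begin{equation}\label{eq:coeff}
\max_r\|B_r\|,\quad\Big\|\sum_rB_rB_r^T\Big\|,\quad\Big\|\sum_rB_r^TB_r\Big\|\ =\ O(1/d).
\end{equation}
Suppose that $X$ and $Z$ contain each element independently with probability $q$. Then Lemma~\ref{lem:freedman} and Chernoff's bound show that $(X,Z)$ is $q$-good with probability at least $1-n^{-2}$.

Put $W_j:=(MD)^{j-1}M$. Up to scaling, $W_j(x,y)$ counts the walks of length $j$ from $x$ to $y$ with arcs in $X$ and inner vertices in $Z$.

\begin{lemma}\label{lem:mix}
If $(X,Z)$ is $q$-good and $h\le j\le k^2$, then all entries of $W_j$ are $(1\pm O(1/\tau))/n$.
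\end{lemma}

\begin{proof}
By (G2) it suffices to treat $W_h$. Fix $x$, and for $j\le h$ let $u_j$ be row $x$ of $W_j$. By (G1) we have $\|MDM-MP\|\le5\eps/q$. Since $u_j=u_{j-1}DM$, it follows that
\begin{equation}\label{eq:step}
\|u_{j+1}-u_jP\|\le\eps'\|u_{j-1}\|\quad\text{for $j\ge2$, where }\eps':=5\eps/q^2.
\end{equation}
Let $w_j:=u_j-u_jJ$, $A:=2/(q^2\sqrt d)$, $B:=1/(q\sqrt n)$ and $\sigma:=\rho+\sqrt{\eps'}$. The entries of $u_j$ sum to at most $2/q$, so $\|u_jJ\|\le2B$. Thus
\[
\|w_{j+1}\|\le\rho\|w_j\|+\eps'(\|w_{j-1}\|+2B).
\]
We have $\|w_1\|\le A/2$, $\|w_2\|\le A$ and $\sigma^2\ge\rho\sigma+\eps'$. By induction, $\|w_j\|\le A\sigma^{j-2}+Bj/h$.

Let $61\tau\le j\le h$. If $\rho\ge h\sqrt{\eps'}$, then $\sigma^{j-2}\le e\rho^{j-2}\le ed/n$. Otherwise $\sigma\le d^{-1/30}$, and $\sigma^{j-2}\le d^{-2\tau}\le1/n$. In both cases $\|u_j\|=O(q^{-2}n^{-1/2})$. So \eqref{eq:step} gives
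\[
u_{64\tau}=u_{62\tau}P^{2\tau}+z,\qquad\text{where }\|z\|\le d^{-1/20}n^{-1/2}.
\]
By \eqref{eq:mix}, the first term has all entries $(1\pm1/\tau)m/n$ for some $m$. Applying (G1) to the all-ones vector shows that $|Z|=(1\pm\eps)qn$. By (G2), the entries of $u_{64\tau}D$ sum to $1\pm2h\eps$. Hence $m=1\pm O(1/\tau)$.

The columns of $W_{64\tau}$ have the same form, by symmetry. The lemma follows from $W_h=W_{64\tau}DW_{64\tau}$, using the Cauchy--Schwarz inequality for the terms which involve $z$.
\end{proof}

A \emph{request} consists of distinct vertices $x,y$, an oriented path of length between $s$ and $1000s$, and a set of one or two colours. To \emph{realise} it is to embed the path in $G$, from $x$ to $y$. Its \emph{end tokens} and \emph{inner tokens} are the tokens of its colours at the ends and at the inner vertices, respectively.

\begin{lemma}\label{lem:link}
Let $\beta\ge\delta$. Consider a family of requests whose multiset of end tokens is $\beta$-sparse, and $\beta$-sparse sets of forbidden tokens and forbidden arcs. In each of the following cases, the requests can be realised by arc-disjoint paths without forbidden arcs, whose inner tokens are distinct, are not forbidden and are not end tokens.
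\begin{enumerate}[label=\rm(\alph*)]
\item $\beta\le\tau^{-3}$. Here we can ensure that the inner tokens and the arcs used are $\tau^2\beta$-sparse.
\item $\beta\le p^4\tau^{-3}$, each request is for a directed path of one colour, and $(X,Z_i)$ is $p$-good for all $i\in[d]$. Here we can ensure that the paths of colour $i$ have their arcs in $X$ and their inner vertices in $Z_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (b) let $q:=p$. In case (a) let $q:=1$ and $D:=I$, read each factor $M$ below as $P$ or $P^T$ according to the orientation, and use \eqref{eq:mix} in place of Lemma~\ref{lem:mix}.

For a request of length $\ell$, let $v_0\dots v_\ell$ be a uniformly random walk of the required kind from $x$ to $y$. Let $0\le a\le\ell-h$. We sum over the vertices strictly between positions $a$ and $a+h$, and use $W_h(v_a,v_{a+h})\le2W_\ell(x,y)$. This shows that any given values of the other vertices have probability at most
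\begin{equation}\label{eq:window}
2\prod_{t\le a}(MD)(v_{t-1},v_t)\prod_{t>a+h}(DM)(v_{t-1},v_t).
\end{equation}
So, up to a constant factor, these vertices are dominated by two independent random walks, one starting at $x$ and one running backwards from $y$. Each step of these walks has probability $O(1/(q^2d))$.

As $\ell\ge3h$, we can choose $a$ so as to retain any two given positions. Hence the walk repeats a vertex with probability $O(\tau^2/(q^2d))$. It uses a forbidden arc, or has an inner token which is forbidden or an end token, with probability $O(\tau\beta/q^2)$. We condition on none of this happening, which at most doubles any probability.

Let $m_i(x)$ be the multiplicity of $(x,i)$ as an end token. The row vector $m_iM$ has entries at most $\beta/q$. By (G2), the entries of $m_i(MD)^t=m_iM(DM)^{t-1}D$ are at most $2\beta/q^2$ for $1\le t\le1000s$. The same holds backwards. So by \eqref{eq:window}, any given token is an inner token of $O(\tau\beta/q^2)$ paths in expectation. Summing over the colours and taking one more step, we see that any given arc lies on $O(\tau\beta/q^4)$ paths in expectation. (For first and last steps, use that there are at most $\beta d$ end tokens at each vertex.)

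Say that two paths conflict if they share an arc or an inner token. Each path has $O(\tau^2\beta/q^4)\le1/4$ conflicts in expectation, so Lemma~\ref{lem:select} applies. In case (a), each quantity in the definition of sparseness has expectation $O(\tau\beta d)$, and each path contributes $O(\tau)$ to it. So Lemma~\ref{lem:select} also gives the required sparseness.
\end{proof}

\section{Main proof}\label{sec:main}

Sections~\ref{sec:hex} and~\ref{sec:net} construct the absorber, and Section~\ref{sec:approx} provides the approximate decomposition. We combine them in Section~\ref{sec:proof}.

\subsection{Hexagons}\label{sec:hex}

In this subsection we identify vertices with unit vectors and write $x\otimes y$ for $e_xe_y^T$. A matrix is \emph{balanced} if all its row and column sums vanish. A \emph{hexagon} is a matrix
\[
\sum_{a=1}^3x_a\otimes y_a-\sum_{a=1}^3x_a\otimes y_{a+1},
\]
where the six vertices are distinct and $y_4:=y_1$. The negative of a hexagon is a hexagon.

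\begin{lemma}\label{lem:hex}
Let $\beta\ge p$ and let $X\subseteq E$ be $\beta$-sparse. There is a multiset $\mathcal R$ of hexagons, with each vertex in at most $\tau^3\beta d$ of them, such that every balanced $\{0,1,-1\}$-matrix supported on $X$ is the sum of a submultiset of $\mathcal R$.
\end{lemma}

\begin{proof}
Let $\Delta:=\beta d$. Since $n\le d^{2\tau}$, there are $r=O(\tau)$ powers of two $n_1,\dots,n_r\in[2,d^{1/10}]$ whose product lies in $(n/4,n/2]$. We view $Q:=[n_1]\times\dots\times[n_r]$ as the set of nodes of a product of $r$ simplices. An edge of this polytope in \emph{direction} $j$ joins two nodes which differ only in coordinate $j$. The $2$-faces are squares, with directions $i<j$, and triangles, with directions $i=j$. Each $2$-face lies in at most $rd^{1/10}$ faces of dimension three.

\emph{Routing.} Choose $\phi\colon V\to Q$ with all fibres of size $2$, $3$ or $4$. Order $Q$ cyclically, and for $z\in Q$ let $a_z,b_z$ be two vertices in the fibre of the successor of $z$. All these vertices are distinct, and $v\notin\{a_{\phi(v)},b_{\phi(v)}\}$ for every $v$. For each edge $zz'$ fix one of its ends $z^*$, and define a linear map on $1$-chains by
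\[
\Phi(z\to z'):=a_{z^*}\otimes(b_{z'}-b_z).
\]
Note that $\Phi$ maps $1$-cycles to balanced matrices.

Let $\pi(z,w)$ be the path from $z$ to $w$ which corrects the coordinates in the order $1,\dots,r$. For each $e=xy\in X$, choose $w_e\in Q$ uniformly and independently, and put $\omega_e:=\pi(\phi(x),w_e)-\pi(\phi(y),w_e)$. An oriented edge $z\to z'$ in direction $j$ lies on $\pi(z_0,w)$ exactly when $z_0$ agrees with $z$ in coordinates $j,\dots,r$ and $w$ agrees with $z'$ in coordinates $1,\dots,j$. Summed over all $z_0$, the probability of this is $1/n_j$. At most $4\Delta$ of our paths start at any node. By Chernoff's bound, we can therefore fix the $w_e$ so that each edge in direction $j$ is used at most $16\Delta/n_j$ times.

For $e=xy\in X$, the matrix
\[
R_e:=x\otimes y-x\otimes b_{\phi(x)}-a_{\phi(y)}\otimes(y-b_{\phi(y)})-\Phi(\omega_e)
\]
is balanced. Let $f$ be a balanced $\{0,1,-1\}$-matrix supported on $X$. The second and third terms of $R_e$ depend only on $x$ and only on $y$, respectively, so they cancel in $\sum_ef(e)R_e$. Thus
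\begin{equation}\label{eq:f}
f=\sum_{e\in X}f(e)R_e+\Phi(g),\qquad\text{where }g:=\sum_{e\in X}f(e)\omega_e.
\end{equation}
Here $g$ is an integral $1$-cycle, and $|g|\le16\Delta/n_j$ on the edges in direction $j$.

\emph{Filling.} Let $z\to z'$ have direction $j$, and let $w\in Q$. The paths $\pi(z,w)$ and $\pi(z',w)$ run in parallel until they merge when coordinate $j$ is corrected. So $(z\to z')+\pi(z',w)-\pi(z,w)$ bounds a $2$-chain $c(z\to z',w)$. This chain consists of at most one square with directions $i,j$ for each $i<j$, and at most one triangle. Orient the edges arbitrarily and put
\[
c_w:=\sum g(z\to z')\,c(z\to z',w).
\]
Then $\partial c_w=g$, because $g$ is a cycle. Let $c$ be the average of $c_w$ over $w\in Q$.

Fix a $2$-face with directions $i\le j$. For it to occur in $c(z\to z',w)$, the edge $zz'$ must agree in coordinates $i,\dots,r$ with one of its at most three sides in direction $j$. This side then determines the first $i$ coordinates of $w$. So the coefficient of the face in $c$ has absolute value at most $48\Delta/(n_in_j)$.

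Fix any $w$. The polytope is contractible, so $c-c_w=\partial t$ for a real $3$-chain $t$. Then $c':=c_w+\partial\lfloor t\rfloor$ is integral and $\partial c'=g$. It differs from $c$ by at most $rd^{1/10}\le\Delta/(n_in_j)$ on each face. So the coefficient of a face $F$ in $c'$ has absolute value at most $m_F:=\lfloor49\Delta/(n_in_j)\rfloor$.

Form a list consisting of $R_e$ and $-R_e$ for each $e\in X$, and of $m_F$ copies of $\Phi(\partial F)$ and of $-\Phi(\partial F)$ for each $2$-face $F$. This list does not depend on $f$, and by \eqref{eq:f} the matrix $f$ is the sum of a sublist.

\emph{Splitting.} Each matrix in the list is balanced, and is given as a sum of $O(\tau)$ terms $\pm x\otimes y$ with $x\ne y$. A node lies in at most $n_in_j$ faces with directions $i,j$, and in at most $n_j$ edges in direction $j$. So each vertex occurs in $O(\tau^2\Delta)$ terms altogether. For each matrix in the list choose four distinct vertices $a,b,a',b'$ which do not occur in it, and replace each term $\pm x\otimes y$ by the hexagon
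\[
\pm\big((x-a)\otimes(y-b)-(a'-a)\otimes(b'-b)\big).
\]
The sum does not change, since the matrix is balanced. If we always choose available vertices which have been used least so far, then each vertex lies in $O(\tau^2\Delta)$ hexagons.
\end{proof}

\subsection{Switching networks}\label{sec:net}

Let $x\ne y$. A \emph{link of type $(x,y)$} is either the arc $xy$ of $G$ or a \emph{wire}. For now, a wire is a formal object, and many wires may have the same type. A \emph{gate} is a set of links with some distinguished subsets, its \emph{states}. In a given state, the gate \emph{uses} the links of that subset. We need three kinds of gates.
\begin{itemize}
\item A \emph{choice gate} has at most $101$ links, all of the same type. It uses any one of them.
\item A \emph{hexagon gate} has six links, whose types are those of a hexagon. It uses either the three of types $(x_a,y_a)$ or the three of types $(x_a,y_{a+1})$.
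\item A \emph{vertex gate} has two vertices $x,y$ and at most $100$ further \emph{optional} vertices. For each optional vertex $v$ it has wires of types $(x,v)$ and $(v,y)$. It selects one optional vertex and uses the two corresponding wires.
\end{itemize}
The vertices which occur in the types of the links are the \emph{roots} of the gate.

\begin{lemma}\label{lem:net}
Let $p\le\beta\le\tau^{-4}$, let $X\subseteq E$ be $\beta$-sparse and let $X_0\subseteq X$. There is a family of choice gates and hexagon gates with the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item Each arc of $X$ is a link, each wire belongs to exactly two gates, and each vertex is a root of $O(\tau^3\beta d)$ gates.
\item Suppose that $Y\subseteq X$ has the same in- and outdegrees as $X_0$. Then the states can be chosen so that no arc of $X\sm Y$ is used and every other link is used by exactly one gate.
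\end{enumerate}
\end{lemma}

\begin{proof}
We start with the \emph{outer} gates. For each $xy\in X$ take a choice gate consisting of the arc $xy$ and a new wire. For each hexagon in the multiset $\mathcal R$ from Lemma~\ref{lem:hex}, take a hexagon gate with six new wires. A wire is \emph{offered} if its outer gate does not use it. In the \emph{initial position}, the gate of $xy$ uses its arc if and only if $xy\in X_0$, and each hexagon gate uses the wires of its positive terms. Let $T(x,y)$ be the number of wires of type $(x,y)$, and let $m(x,y)$ be the number of them which are offered in the initial position.

Given $Y$, write $\one_{X_0}-\one_Y$ as the sum of a submultiset $\mathcal R'$ of $\mathcal R$. Let the gate of $xy$ use its arc if and only if $xy\in Y$, and switch the gates of $\mathcal R'$. This changes the matrix of numbers of offered wires by $\one_Y-\one_{X_0}+\sum\mathcal R'=0$. So it suffices to add, for each type $(x,y)$ which occurs, gates which can use any $m(x,y)$ of its $T(x,y)$ wires, and all of their other links, exactly once.

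Take $H=H(T(x,y),m(x,y))$ from Lemma~\ref{lem:template}, and add the following gates.
\begin{itemize}
\item For each $u\in U$, add a choice gate of type $(x,y)$. Give the $T(x,y)$ wires to the gates of the special vertices, one each.
\item For each $u'\in U'$, take three private arcs $xb$, $ab'$, $a'y$ of $E\sm X$ on six distinct vertices. Add two choice gates, of types $(a,b)$ and $(a',b')$.
\item For each edge $uu'$ of $H$, add a hexagon gate. One state consists of the three arcs of $u'$. The other consists of three new wires of types $(x,y)$, $(a,b)$, $(a',b')$. These wires also belong to the gate of $u$ and to the two gates of $u'$, respectively.
\end{itemize}
Suppose that $m(x,y)$ wires are offered. Delete the corresponding special vertices and take a perfect matching of the rest of $H$. Let the hexagon gates of the matching edges use their arcs, and let the other new hexagon gates use their wires. Then each private arc is used once. Each new choice gate has exactly one wire which is still unused, and it uses this wire. This proves (ii).

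It remains to choose the private arcs. For each $u'$, take a uniformly random arc leaving $x$, a uniformly random arc entering $y$ and a uniformly random arc of $G$, conditioned on being vertex-disjoint and outside $X$. Each vertex plays the role of $x$ or $y$ for $O(\tau^3\beta d)$ triples. So, in expectation, each arc is chosen $O(\tau^3\beta)$ times and each vertex is chosen $O(\tau^3\beta d)$ times. Lemma~\ref{lem:select} gives a choice of distinct arcs for which (i) holds.
\end{proof}

We now turn gates into subgraphs of $G$. Write $s=4j+1$. A wire $W$ of type $(x,y)$ is embedded as an alternating path
\[
x=u_0\to v_1\leftarrow u_1\to v_2\leftarrow\dots\leftarrow u_{2j}\to v_{2j+1}=y.
\]
Let $W^+$ consist of the arcs $u_av_{a+1}$, and let $W^-$ consist of the arcs $u_av_a$. Each gate will also have some \emph{connectors}, which are directed paths of length $s$. In a given state, the gate \emph{covers} its connectors, the arcs which it uses, $W^+$ for each wire $W$ which it uses, and $W^-$ for each of its other wires. So if a wire belongs to two gates and exactly one of them uses it, then each of its arcs is covered exactly once.

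\begin{lemma}\label{lem:gate}
Suppose that the wires of a gate are embedded so that their inner vertices are distinct and are not roots of the gate. There are disjoint ordered pairs of inner vertices and non-optional roots with the following property. Join each pair by a connector, using new and distinct inner vertices. Then in every state the covered arcs form vertex-disjoint directed paths, called \emph{strands}, of length at most $450s$. The ends and the length of each strand do not depend on the state. Together, the strands contain all vertices of the construction except the optional vertices which are not selected.
\end{lemma}

\begin{proof}
For each wire, add a connector from $v_a$ to $u_{2j+1-a}$ for each $a\in[j]$. We denote connectors by $\leadsto$. If the wire is not used, we obtain the paths
\[
u_a\to v_a\leadsto u_{2j+1-a}\to v_{2j+1-a}\qquad(1\le a\le j).
\]
If it is used, we obtain the arc $u_j\to v_{j+1}$ and the paths
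\[
u_a\to v_{a+1}\leadsto u_{2j-a}\to v_{2j+1-a}\qquad(0\le a<j).
\]
In both cases there is a path of length $s+2$ from $u_a$ to $v_{2j+1-a}$ for each $1\le a<j$. These paths are strands. In both cases there is also a \emph{middle path} from $u_j$ to $v_{j+1}$. Finally, there is a path from $x$ to $y$ exactly when the wire is used.

Thus the links used by a choice gate or a vertex gate give one path from $x$ to $y$. For a hexagon gate add connectors $y_1\leadsto x_2$ and $y_2\leadsto x_3$. The two states then give paths which visit the roots in the orders $x_1y_1x_2y_2x_3y_3$ and $x_1y_2x_3y_1x_2y_3$. So in every case we have one path whose ends do not depend on the state.

Append the middle paths of all wires of the gate to this path, in a fixed order, using further connectors. This is the last strand. There are at most $200$ wires, so its length is at most $450s$. The total number of vertices and the lengths of all other strands are independent of the state, so the same holds for its length.
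\end{proof}

\subsection{Approximate decompositions}\label{sec:approx}

Let $\eta:=\tau^{-5}$. We say that $E'\subseteq E$ and $V_1,\dots,V_d\subseteq V$ form a \emph{remainder} if
\begin{itemize}
\item the arcs of $E\sm E'$ and the tokens $(v,i)$ with $v\notin V_i$ are $\eta$-sparse, and
\item each vertex $v$ has in- and outdegree $|\{i:v\in V_i\}|\pm d^{2/3}$ in $E'$.
\end{itemize}
The leftover of our packing has to be much sparser than $\eta$. So we first correct the irregularities of the remainder by means of weights. Let $E_i$ be the set of arcs of $E'$ inside $V_i$.

\begin{lemma}\label{lem:boost}
For every remainder there are matrices $P_1,\dots,P_d$ with the following properties. The matrix $P_i$ has entries $(1\pm\tau^2\eta)/d$ on $E_i$ and zero elsewhere. Its row and column sums at the vertices of $V_i$ are $1\pm2d^{-1/3}$. Moreover, $\sum_iP_i(e)=1\pm2d^{-1/3}$ for each $e\in E'$.
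\end{lemma}

\begin{proof}
Let $a,b\in\mathbb R^V$ have equal sums, and entries of absolute value at most $\kappa$. We first find a matrix $K(a,b)$ supported on $E$, with row sums $a$, column sums $b$ and entries $O(\tau\kappa/d)$. Subtracting a multiple of $P$, we may assume that both sums are zero. By linearity and symmetry we may then assume that $b=0$. By \eqref{eq:mix}, the matrix $(PP^T)^\tau$ at least halves the maximum norm of a vector with sum zero. So $\psi:=\sum_{t\ge0}(PP^T)^ta$ has entries $O(\tau\kappa)$. The matrix with entries $P(x,y)\big(\psi(x)-(P^T\psi)(y)\big)$ is as required.

Start with $P_i=\one_{E_i}/d$. Let $a_i$ and $b_i$ be obtained by subtracting the row sums and the column sums of $P_i$, respectively, from $\one_{V_i}$. Let $c:=\one_{E'}-\sum_iP_i$. Let $\kappa$ be the largest absolute value of an entry of any $a_i$, $b_i$ or $c$. Initially $\kappa\le2\eta$. Put
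\[
\Gamma_i:=K(a_i,b_i)+\frac1d\Big(c-\sum_{j}K(a_j,b_j)\Big).
\]
Then $\sum_i\Gamma_i=c$, and $\Gamma_i$ has entries $O(\tau\kappa/d)$. Its row sum at $x$ is
\[
a_i(x)+\frac{d^+_{E'}(x)-|\{j:x\in V_j\}|}{d}=a_i(x)\pm d^{-1/3},
\]
and similarly for its column sums.

Add to $P_i$ the restriction of $\Gamma_i$ to $E_i$. For a row or column in $V_i$, and for an arc of $E'$, the restriction omits at most $2\eta d$ terms of the relevant sum. All other errors remain zero. So the new value of $\kappa$ is at most $d^{-1/3}+O(\tau\eta\kappa)$. This is at most $5\kappa/6$ as long as $\kappa>2d^{-1/3}$. We repeat the step until $\kappa\le2d^{-1/3}$. In total, each entry changes by $O(\tau\eta/d)$.
\end{proof}

\begin{lemma}\label{lem:nibble}
Consider a remainder. For each $i\in[d]$, let $(\theta_{i\ell})_\ell$ be a probability distribution on the integers in $[1000s,k^2]$ whose non-zero values are at least $k^{-3}$. Then there are families $\mathcal C_i$ of vertex-disjoint directed cycles in $E_i$ such that
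\begin{enumerate}[label=\rm(\roman*)]
\item the cycles of all the families are arc-disjoint;
\item $\mathcal C_i$ has at most $(1+\delta)\theta_{i\ell}|V_i|/\ell$ cycles of each length $\ell$;
\item the uncovered arcs of $E'$, and the tokens $(v,i)$ with $v\in V_i$ not covered by $\mathcal C_i$, are $\tau\delta$-sparse.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the matrices $P_i$ from Lemma~\ref{lem:boost}. The arcs of $G$ and all tokens are called \emph{resources}. The arcs of $E'$ and the tokens $(v,i)$ with $v\in V_i$ are \emph{relevant}. A cycle of colour $i$ \emph{contains} its arcs and the tokens of colour $i$ at its vertices.

We run a random process in which all resources are alive at the start, and die one by one or in cycles. Let $\zeta:=n^{-3}$ and $q_t:=(1-(1+\delta)\zeta)^t$. The process ends at the first time $t^*$ with $q_{t^*}\le\delta$, so $\zeta t^*=O(\log\tau)$. At time $t$ write $q=q_t$. Let $X$ be the set of living arcs, and let $Z_i$ be the set of vertices whose token of colour $i$ is alive. Let $D_i$ be the diagonal matrix with diagonal $\one_{Z_i}/q$, and let $M_i$ be the restriction of $P_i/q$ to $X$. We stop early if one of the following fails. They all hold at the start.
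\begin{enumerate}[label=(N\arabic*)]
\item Each pair $(X,Z_i)$ is $q$-good.
\item At the vertices of $V_i$, the row sums of $M_iD_i$ and the column sums of $D_iM_i$ are $1\pm\eps$. Moreover, $|Z_i\cap V_i|=(1\pm\eps)q|V_i|$.
\item $\sum_iP_i(u,v)D_i(u,u)D_i(v,v)=1\pm\eps$ for each $uv\in E'$.
\item The living arcs and the living tokens are $3q$-sparse.
\end{enumerate}
To a directed $\ell$-cycle $O$ in $E_i$ of colour $i$, all of whose resources are alive, give the weight
\[
w(i,O):=\theta_{i\ell}\,q|V_i|\prod_{e\in O}\frac{M_i(e)}{q}.
\]
The \emph{load} of a resource is the total weight of the cycles which contain it.

\begin{claim}
Suppose that {\rm(N1)--(N3)} hold. Then each living relevant resource has load $1\pm\delta$. The $\ell$-cycles of colour $i$ have total weight at most $(1+\delta)\theta_{i\ell}q|V_i|/\ell$. The cycles which contain two given tokens, or a given token and a given arc, have total weight at most $d^{-1/2}$.
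\end{claim}

To prove the claim, fix $i$ and put $W'_j:=(M_iD_i)^{j-1}M_i$. As $P_i\le(1+\tau^2\eta)P$ entrywise, Lemma~\ref{lem:mix} shows that the entries of $W'_h$ are at most $(1+O(1/\tau))/n$. Let $K$ be the restriction of $(M_iD_i)^h=W_h'D_i$ to $Z_i\cap V_i$, and let $\nu$ be the uniform distribution on this set. By (N2), the row and column sums of $K$ are $1\pm2h\eps$. Its entries are at most $(1+O(1/\tau))/|Z_i\cap V_i|$. So each row of $K$ is within $O(1/\tau)$ of $\nu$ in the $\ell_1$-norm. It follows that every vector $\mu$ with sum $1\pm2k^2\eps$ satisfies
\[
\|\mu K-\nu\|_1\le O(1/\tau)\|\mu-\nu\|_1+O(k^2\eps).
\]
Let $x,y\in V_i$ and $200h\le j\le k^2$. Applying this inequality $162$ times, we see that row $x$ of $(M_iD_i)^{j-h}$ is within $\delta/\tau$ of $\nu$. By (N2) we also have $(\nu W'_h)(y)=(1\pm3h\eps)/|V_i|$. Therefore
\begin{equation}\label{eq:fine}
W'_j(x,y)=(1\pm\delta/10)/|V_i|.
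\end{equation}

Extend the definition of the weights to closed walks. By \eqref{eq:fine}, the closed walks of length $\ell$ which start at $v\in Z_i\cap V_i$ have total weight
\[
\theta_{i\ell}|V_i|W'_\ell(v,v)=(1\pm\delta/10)\theta_{i\ell}.
\]
Similarly, those which start with a living arc $uv\in E_i$ have total weight
\[
(1\pm\delta/10)\,\theta_{i\ell}P_i(u,v)D_i(u,u)D_i(v,v).
\]
Since $W'_h\le2/n$ entrywise, the argument for \eqref{eq:window} applies to these walks. It shows that a proportion $O(k^4/(q^2d))$ of the weight lies on walks which repeat a vertex or visit a further given vertex. Summing over $\ell$, and for arcs also over $i$ using (N3), gives the loads. The other two assertions follow from the same estimates. This proves the claim.

\smallskip
In one step of the process, at most one of the following events happens. A cycle $O$ is added to $\mathcal C_i$, with probability $\zeta w(i,O)$, and its resources die. Or a single living resource is \emph{discarded} and dies, with probability $\zeta(1+\delta-\text{load})$. These probabilities sum to at most $1$. Each living resource dies with probability exactly $(1+\delta)\zeta$.

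We show that the process is unlikely to stop early. For a set $r$ of one or two resources, let $y_t(r):=q_t^{-|r|}$ if all of $r$ is alive, and $y_t(r):=0$ otherwise. After normalisation, each quantity in (N1)--(N4) has the form $\sum_ry_t(r)B_r$. Here the sets $r$ are disjoint and the coefficients satisfy \eqref{eq:coeff}. Pairs $r$ occur only in scalar sums with $\sum_r|B_r|=O(1)$, and they are of the kinds mentioned in the claim.

If $|r|=1$, then $y_t(r)$ is a martingale. If $|r|=2$, then by the claim one step changes it in expectation by a factor $1\pm O(\zeta d^{-1/2})$. So the total expected change of each sum is at most $d^{-1/3}$. At most $2k^2$ terms die in one step, so the martingale part of the sum has differences of norm $O(k^2\delta^{-2}/d)$. For any $m$ matrices we have $(\sum B_r)(\sum B_r)^T\preceq m\sum B_rB_r^T$, and each term dies with probability $O(\zeta)$. Hence both quadratic variations have norm $O(\zeta t^*k^2\delta^{-4}/d)$. By Lemma~\ref{lem:freedman}, the martingale part reaches $\eps/2$ with probability at most $2n\exp(-d^{1/2})$. There are $O(n^2)$ sums, so with high probability (N1)--(N4) hold up to time $t^*$.

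Property (i) holds by construction. By the claim, step $t$ adds an $\ell$-cycle to $\mathcal C_i$ with conditional probability at most $(1+\delta)\zeta q_t\theta_{i\ell}|V_i|/\ell$. These bounds sum to at most $\theta_{i\ell}|V_i|/\ell$, which is zero or at least $n/(2k^5)$. So (ii) holds with high probability, by stochastic domination and Chernoff's bound. A relevant resource is discarded with conditional probability at most $2\delta\zeta$ in each step. In the same way, the discarded relevant resources are $O(\delta\log\tau)$-sparse with high probability. Together with (N4) at time $t^*$, this gives (iii).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} for digraphs}\label{sec:proof}

Let $F_1,\dots,F_d$ be the factor list. Its girth is at least $1000s$. In Steps 2--4, every application of Lemma~\ref{lem:link}(a) forbids all arcs and tokens which were reserved or used earlier.

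\medskip\noindent\emph{Step 1: The reserve.}
Choose $X_1\subseteq E$ and $Z_1,\dots,Z_d\subseteq V$ by including each element independently with probability $p$. Let $Z_i'$ contain each vertex of $Z_i$ with probability $\alpha/p$. Let $X_2$ contain each arc of $E\sm X_1$ with probability $\alpha/(1-p)$. With high probability the following hold, and we fix such an outcome.
\begin{enumerate}[label=(R\arabic*)]
\item Each pair $(X_1,Z_i)$ is $p$-good, and $|Z_i'|=(1\pm0.1)\alpha n$.
\item The arcs of $X_1\cup X_2$ and the tokens $(v,i)$ with $v\in Z_i$ are $3p$-sparse. The tokens $(v,i)$ with $v\in Z'_i$ are $3\alpha$-sparse.
\item Each arc has both ends in $Z_i$ for at least $p^2d/2$ colours $i$.
\item Each vertex $v$ has in- and outdegree $|\{i:v\in Z_i'\}|\pm d^{2/3}/2$ in $X_2$.
\end{enumerate}
The arcs of $X_1\cup X_2$ and the tokens $(v,i)$ with $v\in Z_i$ are now reserved.

\medskip\noindent\emph{Step 2: Absorbing vertices.}
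For each colour $i$, take the graph $H(|Z_i|,|Z_i'|)$ from Lemma~\ref{lem:template}. Identify its special vertices with $Z_i$, and its other vertices in $U$ with distinct vertices outside $Z_i$. For each $u'\in U'$, form a vertex gate of colour $i$ with two new vertices $x,y$. Its optional vertices are the neighbours of $u'$. We need $O(pn)$ vertices outside $Z_i$. Taking them from random sets of density $O(p)$, we make their tokens $O(p)$-sparse. By the choice of $H$,
\begin{equation}\label{eq:vertex}
\begin{minipage}{0.85\textwidth}
for every $S\subseteq Z_i$ with $|S|=|Z_i'|$, the vertex gates of colour $i$ can be set so that they select each vertex of $U\sm S$ once and no vertex of $S$.
\end{minipage}
\end{equation}
Their \emph{base states} are those for $S=Z_i'$. Embed the wires of all these gates by Lemma~\ref{lem:link}(a) with $\beta=\tau p$. Each wire has the colour of its gate.

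Let $X$ consist of $X_1$, $X_2$ and the arcs of these wires. Then $X$ and the tokens reserved or used so far are $\tau^4p$-sparse. Obtain $X_0$ from $X$ by deleting $X_2$ and the arcs which the vertex gates cover in their base states.

\medskip\noindent\emph{Step 3: Absorbing arcs.}
Apply Lemma~\ref{lem:net} to $X$ and $X_0$. We call the resulting gates the \emph{network}, and we reserve all arcs which are links of it. Its \emph{base states} are those for $Y=X_0$.

Give each gate of the network a random colour, chosen among the at least $d/2$ colours in which none of its roots is reserved or used. Two gates conflict if they have the same colour and share a root. Each vertex is a root of $O(\tau^7pd)$ gates. So by Lemma~\ref{lem:select} we can avoid all conflicts and make the tokens of the roots $O(\tau^7p)$-sparse.

Embed the wires of the network by Lemma~\ref{lem:link}(a) with $\beta=\tau^8p$. Each wire has the colours of its two gates. Then embed the connectors of all gates from Steps 2 and 3, each in the colour of its gate, with $\beta=\tau^{11}p$. By Lemma~\ref{lem:gate}, in the base states each colour now has a family of vertex-disjoint strands.

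\medskip\noindent\emph{Step 4: Placing the strands.}
The \emph{cost} of a path is its length plus $s$. For each colour choose two unreserved and unused vertices, in such a way that no vertex is chosen more than five times. This can be done greedily, since $d<n$.

Go through the cycles of $F_i$ in any order. Assign strands of colour $i$ to the current cycle, of length $\ell$ say, as long as their total cost stays at most $\ell-2s$. When the next strand does not fit, request paths which join the assigned strands into a directed $\ell$-cycle, and move to the next cycle. All but one of these paths have length $s$, and the last has length between $s$ and $500s$. The strands in such a cycle have total cost at least $\ell/2$. All strands of colour $i$ together cost less than $n/2$, so we do not run out of cycles.

When no strands remain, request paths of length $s$ which join the strands of the current cycle into one directed path between the two chosen vertices. This \emph{open path} has cost at most $\ell$, and it stays assigned to the current cycle. Realise all the requests by Lemma~\ref{lem:link}(a) with $\beta=\tau^{14}p$.

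Let $E'$ be the set of arcs which are neither reserved nor used. Let $V_i$ be the set of vertices whose token of colour $i$ is neither reserved nor used. The reserved and used arcs and tokens are $\tau^{17}p$-sparse, and hence $\eta$-sparse. In the base states, the cycles and the open path of colour $i$ cover exactly $V\sm(V_i\cup Z_i')$. Over all colours, they decompose $E\sm(E'\cup X_2)$. Each vertex is an end of at most five open paths. So (R4) shows that $E',V_1,\dots,V_d$ form a remainder.

\medskip\noindent\emph{Step 5: The approximate decomposition.}
The \emph{spare length} of an unfinished cycle of $F_i$ is its length minus the total cost of the paths assigned to it. At present the spare lengths in $F_i$ sum to $|V_i|+|Z_i'|-s+1$.

We now define \emph{slots}. An unfinished cycle of length $\ell\le k^2$ to which nothing is assigned has one slot, of length $\ell$. Any other unfinished cycle, of spare length $r$ say, has $\lfloor r/(k+s)\rfloor$ \emph{path slots} of length $k$. If the slots of some length in $F_i$ have total length less than $n/k^3$, we delete them. The total length $S_i$ of the remaining slots of $F_i$ satisfies
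\[
n\ge S_i\ge|V_i|+|Z_i'|-O(\tau n/k)\ge(1+\delta)|V_i|.
\]
Let $\theta_{i\ell}$ be the proportion of $S_i$ which comes from slots of length $\ell$, and apply Lemma~\ref{lem:nibble}. By (ii), the cycles of $\mathcal C_i$ can be placed in distinct slots of the right lengths.

If a cycle of $\mathcal C_i$ is placed in a path slot, we delete a uniformly random arc from it, and assign the resulting path to the corresponding cycle of $F_i$. Every other cycle of $\mathcal C_i$ finishes a cycle of $F_i$. By Chernoff's bound, we may assume that the deleted arcs and the end tokens of the new paths are $O(\delta)$-sparse. Let $L$ be the set of arcs of $E'$ which are now uncovered. Let $U_i$ be the set of vertices of $V_i$ which are uncovered in colour $i$. Then $L$ and the tokens of the sets $U_i$ are $2\tau\delta$-sparse.

\medskip\noindent\emph{Step 6: Completing the factors.}
Give each arc of $L$ a random colour $i$ such that both its ends lie in $Z_i$. By (R3), each token is hit $O(\tau\delta/p^2)=O(\tau^{-109})$ times in expectation. By Lemma~\ref{lem:select}, we may assume that the arcs of each colour are vertex-disjoint and that their end tokens are $O(\tau^{-109})$-sparse.

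The \emph{pieces} of colour $i$ are the open path, the paths from Step 5, the arcs of $L$ of colour $i$, and the vertices of $U_i$, which we view as paths of length zero. There are $O(\tau^{-109}n)$ pieces. We assign the pieces of the last two kinds, one at a time, to unfinished cycles with enough spare length. Throughout, the spare lengths sum to
\[
|Z_i'|\pm O(\tau^{-108}n)=(1\pm0.2)\alpha n.
\]
If we got stuck, then each unfinished cycle would have spare length at most $s$, and so would contain a piece. The spare lengths would then sum to $O(\tau^{-108}n)$, a contradiction.

Next, add unused vertices of $Z_i'$ as further pieces, each of cost $s$, until all spare lengths are less than $s$. We need at most $2\alpha n/s$ vertices, so $Z_i'$ has enough. For each unfinished cycle, request directed paths of lengths in $[s,2s)$ which join its pieces into a directed cycle of the right length. The end tokens are $O(\alpha)$-sparse, and $O(\alpha)\le p^4\tau^{-3}$. So Lemma~\ref{lem:link}(b) realises the requests with arcs in $X_1$ and with inner vertices in the respective sets $Z_i$. At this point we ignore which vertices of $Z_i$ the vertex gates select.

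Let $S$ be the set of vertices of $Z_i$ used in colour $i$ in this step. The cycles of colour $i$ have $n$ positions in total. Each vertex outside $Z_i$ occupies exactly one of them, and the vertex gates fill $|Z_i|-|Z_i'|$ positions with vertices of $Z_i$. Hence $|S|=|Z_i'|$. Reset the vertex gates according to \eqref{eq:vertex}. The strands keep their ends and lengths, so colour $i$ is now a spanning copy of $F_i$.

\medskip\noindent\emph{Step 7: Switching the network.}
Let $B\subseteq X$ consist of the arcs of the paths realised in Step 6 and the arcs of $X$ now covered by vertex gates. No arc occurs twice here. Our $d$ factors cover each arc of $E\sm X$ exactly once. On $X$, they cover $B$ and also, through the network, $X_0$. All factors are spanning and $G$ is $d$-regular, so the matrix $\one_{X_0}+\one_B-\one_X$ is balanced. In other words, $Y:=X\sm B$ has the same in- and outdegrees as $X_0$.

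Put the network into the states given by Lemma~\ref{lem:net}(ii) for $Y$. By Lemma~\ref{lem:gate}, each colour $i$ is still a spanning copy of $F_i$. The network now covers $Y$ in place of $X_0$, and it covers the same arcs outside $X$ as before. So every arc of $G$ is covered exactly once. \qed

\subsection{Proofs of the remaining statements}

\begin{proof}[Proof of Theorem~\ref{thm:main} for graphs]
Let $\rho:=\lambda(G)/d$. As before, $n\le d^{2\tau}$, and $\log n\le d^{1/1000}$ if $C$ is large. Decompose $G$ into cycles, and orient each cycle in one of its two directions, independently at random. This gives a $(d/2)$-regular digraph $\vec G$ with adjacency matrix $(A+S)/2$. Here $A$ is the adjacency matrix of $G$, and $S$ is a sum of independent skew-symmetric matrices with mean zero, one for each cycle. Each of them has norm at most $2$ and is supported on the vertices of its cycle. Lemma~\ref{lem:freedman} with $R=2$ and $\sigma^2=2d$ gives an orientation with $\|S\|\le d^{2/3}$. Then
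\[
\rho':=\frac{\lambda(\vec G)}{d/2}\le\rho+d^{-1/3}.
\]
If $\rho\ge8\tau d^{-1/3}$, then $\rho'^{\,8\tau}\le e\rho^{8\tau}\le e2^{-7}d/(\tau n)$. Otherwise $\rho'\le d^{-1/4}$, and $\rho'^{\,8\tau}\le1/n$. In both cases $\rho'^{\,8\tau}\le(d/2)/(8\tau n)$. Orient the cycles of the factor list, and apply the directed case to $\vec G$ with $8\tau$ in place of $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Choose an integer $\tau_0\ge2$ such that $(1-\gamma)^{t/2}\le1/t$ for all $t\ge\tau_0$. Let $\tau:=\tau_0+2\lceil\log(n/d)/\log(d/\lambda)\rceil$. Then $(\lambda/d)^\tau\le d/(\tau n)$. Moreover, $\tau/\log n$ is bounded in terms of $\gamma$. So Theorem~\ref{thm:main} applies if $C$ is large in terms of $\gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
With high probability, a random $d$-regular graph has $\lambda=O(\sqrt d)$; see \cite{CGJ,TY}, and pass to the complement if $d>n/2$. This gives (i).

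Let $A$ be the adjacency matrix of a regular tournament on $n=2d+1$ vertices. Then $A+A^T+I$ is the all-ones matrix. So $A$ is normal, and its eigenvalues other than $d$ have real part $-1/2$. They are algebraic integers, so they are not real and come in conjugate pairs. Hence $2\lambda^2\le nd-d^2=d(d+1)$. Thus $\lambda\le0.9d$ for $d\ge2$, and (ii) follows.
\end{proof}

\section{Concluding remarks}\label{sec:end}

We have made no effort to optimise the constants. For random regular graphs it would be interesting to know the exact relation between density and girth. A typical edge lies in an $\ell$-cycle once $d$ is somewhat larger than $n^{1/(\ell-1)}$. Does $d\ge n^{1/(\ell-1)+o(1)}$ already give a decomposition into every factor list of girth at least $\ell$? Corollary~\ref{cor} shows that this exponent is correct up to a constant factor.

The main obstacle to Conjecture~\ref{conj} lies in Lemma~\ref{lem:net}. Our network has a gate for every reserved arc, and each gate needs a number of arcs which is polynomial in $\tau$. If $d$ is constant, then $\tau$ has order at least $\log n$, and $G$ has room for only $o(n)$ gates. The reserve would then have to miss almost all vertices.

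Finally, our assumptions exclude bipartite hosts. We expect that Theorem~\ref{thm:main} has an analogue for bipartite expanders and factors whose cycles are all even.

\end{document}
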